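# Lelong numbers and universal diameter lower bounds for the Kähler–Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Zhang proved that the diameter of a Kähler–Ricci flow stays bounded away from zero at a finite-time singularity unless the limiting class vanishes. We bound the diameter from below in terms of the singular time and one intersection number, with a constant depending only on the dimension. The bound is independent of the initial metric in its class, and for polarized manifolds the resulting bound on the final diameter is a dimensional constant. We prove the corresponding bound for the $2m$-dimensional Hausdorff content, where $m$ is the numerical dimension of the limiting class, and show that the singular-time limit has Hausdorff dimension exactly $2m$. The main tool is a universal inequality between Lelong numbers and distances along the flow.

## 1. Introduction

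Let $X$ be a compact connected Kähler manifold of dimension $n$, and let $\omega_t$ solve $\partial_t\omega_t=-\operatorname{Ric}(\omega_t)$. The solution exists as long as $[\omega_t]=[\omega_0]-2\pi t\,c_1(X)$ is Kähler [TiZ]. When the maximal time $T$ is finite, put
$$\alpha=[\omega_0]-2\pi T c_1(X).$$
If $\alpha=0$, then $X$ is Fano and the diameter tends to zero, by Perelman's estimates [ST].

### Known results

* If $\alpha\ne0$, then $\liminf_{t\to T}\operatorname{diam}(X,\omega_t)>0$. This is the main theorem of J. Zhang [Z]. Earlier cases are due to Song [So], Tosatti–Y. Zhang [ToZ] and Das–Hacon [DH].
* Hacon and Xie [HX] then proved the transcendental base-point-free theorem: $\alpha$ is the pullback of a Kähler class under a contraction $f:X\to Y$.
* Jian and Song [JS1, JS2] proved that the scalar curvature is $O((T-t)^{-1})$, and that $(X,\omega_t)$ converges in the Gromov–Hausdorff sense to a metric space $(Y,d_T)$ homeomorphic to $Y$. For $\alpha^n>0$, see also Li–Zhang [LZ].

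The diameter lower bounds in these works come from the parabolic Schwarz lemma, and their constants depend on the metric $\omega_0$. They leave open whether the final diameter can be made arbitrarily small by varying $\omega_0$ in a fixed class.

When $\alpha^n>0$, the volume non-inflation estimate excludes this ([QZ2, CW], in the form of [B, Theorem 8.1]), and it gives the case $m=n$ of Theorem 1.1 below. In the collapsing case it gives only a bound that tends to zero.

### New results

Throughout, $c_n$ and $C_n$ denote positive constants depending only on $n$. Set
$$m=\max\{k:\alpha^k\neq0\},\qquad V=\alpha^m\cdot c_1(X)^{n-m}.$$
The number $V$ is positive (see §7).

**Theorem 1.1.** *Suppose $T<\infty$ and $\alpha\neq0$. Then for every $t\in(0,T)$,*
$$\operatorname{diam}(X,\omega_t)^2\ \ge\ c_n\,\frac tT\,\min\{T,\ V^{1/m}\}. \tag{1.1}$$
*More generally, every cover of $(X,\omega_t)$ by open balls of radii $r_j\le\sqrt t$ satisfies*
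$$\sum_j r_j^{2m}\ \ge\ c_n\,(t/T)^m\,V. \tag{1.2}$$

**Corollary 1.2.**

(a) *(Universal gap.) Suppose $[\omega_0]=2\pi c_1(L)$ for an ample line bundle $L$, and $T<\infty$. Then either $\alpha=0$, or $\operatorname{diam}(X,\omega_t)^2\ge c_n\,t/T$ for all $t<T$.*

(b) *(Stability of extinction.) Fix a norm on $H^{1,1}(X,\mathbb R)$ and a compact subset $\mathcal K$ of the Kähler cone. There is $c>0$ such that, for every flow on $X$ and every time $t>0$ with $[\omega_0]/t\in\mathcal K$,*
$$\operatorname{diam}(X,\omega_t)^2\ \ge\ c\,\big\|[\omega_0]-2\pi t\,c_1(X)\big\|.$$

**Theorem 1.3.** *Suppose $T<\infty$ and $\alpha\ne0$. Then $(Y,d_T)$ has Hausdorff and Minkowski dimension $2m$, and*
$$c_nV\le \mathcal H^{2m}(Y,d_T)<\infty .$$

To see that the orders are optimal, take a product of Fubini–Study metrics on $\mathbb P^{n-m}\times\mathbb P^m$ whose first factor collapses first. The squared final diameter is comparable to $V^{1/m}$, and $V/T^m$ can be any positive number. So (1.1), (1.2) and the linear rate in Corollary 1.2(b) are sharp up to constants.

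The minimum with $T$ cannot be dropped. On $\mathbb P^1\times\Sigma$ with $T=1$, where $\Sigma$ is a hyperbolic curve of genus $g$ and diameter $O(\log g)$, the number $V$ is comparable to $g$.

The lower bounds all come from one inequality. For a quasi-plurisubharmonic function $\psi$, write
$$\operatorname{Lel}(\psi,y)=\liminf_{z\to y}\frac{\psi(z)}{\log|z-y|^2},\qquad c_y(\psi)=\sup\{c\ge0: e^{-c\psi}\text{ is integrable near }y\}.$$
For a pseudoeffective class $\beta$ with smooth representative $\theta$, let $\lambda(\beta)$ be the supremum of all Lelong numbers of $\theta$-psh functions.

**Theorem 1.4.** *Let $(\omega_s)_{s\in[0,t]}$ be any Kähler–Ricci flow on $X$, and let $\psi$ be $\omega_t$-psh. For all $x,y\in X$ and $0<\tau\le t$,*
$$\frac{\operatorname{Lel}(\psi,y)}{n}\le\frac1{c_y(\psi)}\le C_n\,e^{2d_t(x,y)^2/\tau}\Big(\tau+\sup_X\psi-\psi(x)\Big). \tag{1.3}$$
*In particular,*
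$$\operatorname{diam}(X,\omega_t)^2\ge c_n\min\{t,\ \lambda([\omega_t])\}. \tag{1.4}$$

The first inequality in (1.3) is elementary. The second assumes no curvature, volume or entropy bound. It applies, for example, to Ricci-flat Kähler metrics, where it gives $\lambda([\omega])\le C_n\operatorname{diam}(X,\omega)^2$.

### Method

We move a small multiple of $\psi$ to earlier times and form a plurisubharmonic envelope $P\le0$. The contact set $\{P=0\}$ fills a definite fraction of a suitable ball (§3). At one of these earlier times it therefore has definite heat kernel measure (§4). Convexity of the flow in its initial data turns this into exponential integrability of $\psi$ (§5).

The convexity is Berman's plurisubharmonic variation principle [Be]. The use of contact sets is suggested by Ross–Witt Nyström [RW], and the relation between flow time and integrability exponents by Di Nezza–Lu [DL].

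Theorem 1.4 uses no birational geometry. Theorem 1.1 and Corollary 1.2 use [HX]. Only Theorem 1.3 uses [JS1, JS2].

## 2. Conventions and tools

We use the Riemannian metric $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\operatorname{Ric}_g$, and
$$\Delta=\operatorname{tr}_\omega i\partial\bar\partial,\qquad R=\operatorname{tr}_\omega\operatorname{Ric}(\omega),\qquad i\partial h\wedge\bar\partial h\le|\nabla h|^2\omega .$$
The Riemannian measure $\operatorname{vol}$ is a dimensional multiple of $\omega^n$.

Put $\varphi_s=\int_0^s\log(\omega_r^n/\omega_0^n)\,dr$. The flow equation and the maximum principle for $R$ give
$$\omega_s=\omega_0-s\operatorname{Ric}(\omega_0)+i\partial\bar\partial\varphi_s,\qquad \ddot\varphi_s=-R\le n/s. \tag{2.1}$$

Let $K(x,t;y,s)$ be the heat kernel of the flow. The measures $\nu_{x,t;s}=K(x,t;\cdot,s)\operatorname{vol}_s$ are probability measures, and for smooth $h$,
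$$h(x,t)-\int h(\cdot,s)\,d\nu_{x,t;s}=\int_s^t\!\!\int(\partial_r-\Delta)h\;d\nu_{x,t;r}\,dr. \tag{2.2}$$

We use four known results.

**(T1) Harnack inequality** [QZ1]. If $0<h\le1$ solves the heat equation on $(s,t]$, then $|\nabla\log h|^2\le (t-s)^{-1}\log(1/h)$ at time $t$. Hence
$$h(y,t)\ge h(x,t)^2\,e^{-d_t(x,y)^2/(2(t-s))}.$$

**(T2) Concentration** [B, Proposition 3.12]. For each $x$ and $s<t$ there is a point $z$ with $\int d_s(z,\cdot)^2\,d\nu_{x,t;s}\le C_n(t-s)$.

**(T3) Kernel bound** [B, Proposition 5.2 and Theorem 7.1]. The quantity
$$\int\log K(x,t;\cdot,s)\,d\nu_{x,t;s}+n\log(t-s)$$
is nonincreasing in $s$. Up to an additive constant, it is minus the pointed Nash entropy. Moreover,
$$\sup_X\log K(x,t;\cdot,s)\le\int\log K(x,t;\cdot,s)\,d\nu_{x,t;s}+C,$$
where $C$ depends only on $n$ and a lower bound for $(t-s)R$ on $X\times[s,t]$.

**(T4) Envelopes** [DR, BT]. Let $\omega$ be Kähler and let $b_0,b_1$ be smooth. The largest $\omega$-psh function $P\le\min(b_0,b_1)$ has bounded Laplacian, so it lies in $W^{2,p}$ for every finite $p$. The measure $(\omega+i\partial\bar\partial P)^n$ vanishes on $\{P<\min(b_0,b_1)\}$.

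## 3. The volume of a contact set

In this section $\omega$ is an arbitrary Kähler metric, and $\omega_u=\omega+i\partial\bar\partial u$.

**Lemma 3.1.** *Let $u\le0$ be smooth with $\omega_u\ge\omega/2$, and let $0<\delta\le1$. Let $P$ be the largest $\omega$-psh function below $\min(0,u+\delta)$. For concentric balls $B=B(z,r)$ and $B'=B(z,r+1)$,*
$$\operatorname{vol}\big(B\cap\{u\ge-\delta/2\}\big)\le A_0\Big(\operatorname{vol}\big(B'\cap\{P=0\}\big)+\delta\operatorname{vol}(B')\Big),$$
*where $A_0\geq1$ depends only on $n$.*

*Proof.* We have $u\le P\le u+\delta$. Put $v=(u+P)/2$ and $U=e^v\in(0,1]$. Then
$$\omega_U\ge(1-U)\omega+U\omega_v\ge U\omega_v\ge0. \tag{3.1}$$
By (T4), all forms below have bounded coefficients. The integrations by parts follow by smooth approximation in $W^{2,p}$.

*Step 1: a Chern–Levine–Nirenberg estimate with Lipschitz cutoffs.* Let $S=\omega_U^k\wedge\omega^{n-1-k}$ with $0\le k\le n-1$, and let $\chi$ be Lipschitz. Integration by parts and Cauchy–Schwarz give
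$$\int\chi^2(1+U)\,i\partial\bar\partial U\wedge S\le-\frac12\int\chi^2\, i\partial U\wedge\bar\partial U\wedge S+8\int i\partial\chi\wedge\bar\partial\chi\wedge S .$$
Therefore
$$\int\chi^2\Big(\omega_U+\frac12 i\partial U\wedge\bar\partial U\Big)\wedge S\le\int\big(2\chi^2+8|\nabla\chi|^2\big)\,\omega\wedge S. \tag{3.2}$$
Apply this for $k=0,\dots,n-2$ with distance cutoffs, decreasing the radius by $1/n$ each time. We obtain
$$\int_{B(z,r+1/n)}\omega\wedge\omega_U^{n-1}\le C_n\int_{B'}\omega^n .$$
Now fix $0\le\chi\le1$ with $\chi=1$ on $B$, $\chi=0$ outside $B(z,r+1/n)$, and $|\nabla\chi|\le n$. The last estimate and (3.2) with $k=n-1$ give
$$\int\big(i\partial\chi\wedge\bar\partial\chi+\chi^2\,i\partial U\wedge\bar\partial U\big)\wedge\omega_U^{n-1}\le C_n\int_{B'}\omega^n. \tag{3.3}$$

Set $\zeta=\chi U^n$ and $\Theta=\sum_{j=0}^{n-1}\omega_u^j\wedge\omega_P^{n-1-j}$. By (3.1),
$$\Theta\le(2\omega_v)^{n-1}\le2^{n-1}U^{1-n}\omega_U^{n-1}.$$
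Also
$$i\partial\zeta\wedge\bar\partial\zeta\le2U^{2n}\,i\partial\chi\wedge\bar\partial\chi+2n^2U^{2n-2}\chi^2\,i\partial U\wedge\bar\partial U.$$
So (3.3) yields
$$\int i\partial\zeta\wedge\bar\partial\zeta\wedge\Theta\le C_n\int_{B'}\omega^n. \tag{3.4}$$

*Step 2: comparison of Monge–Ampère measures.* Put $w=u+\delta-P\in[0,\delta]$. Since $\omega_u^n-\omega_P^n=i\partial\bar\partial w\wedge\Theta$,
$$\begin{aligned}\int\zeta^2w\,(\omega_u^n-\omega_P^n)&=\int\big(w^2\,i\partial\zeta\wedge\bar\partial\zeta-i\partial(\zeta w)\wedge\bar\partial(\zeta w)\big)\wedge\Theta\\&\le C_n\delta^2\int_{B'}\omega^n.\end{aligned}$$
The measure $\omega_P^n$ is carried by $\{P=0\}\cup\{w=0\}$. On $\{P=0\}$ the second derivatives of $P$ vanish almost everywhere. Thus
$$\int\zeta^2w\,\omega_P^n\le\delta\int_{B'\cap\{P=0\}}\omega^n.$$
On $B\cap\{u\ge-\delta/2\}$ we have $w\ge\delta/2$, $\zeta^2\ge e^{-n}$ and $\omega_u^n\ge2^{-n}\omega^n$. Combine these estimates and divide by $\delta$. ∎

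## 4. From volume to heat kernel measure

In §§4–5 the flow is defined on $[0,4]$. By (2.1), $R\ge-n$ on $[1,4]$. Consequently, for any bounded solution $h$ of the heat equation on a subinterval of $[1,4]$,
$$e^{-ns}\int h_+\,d\operatorname{vol}_s\quad\text{is nonincreasing in }s. \tag{4.1}$$

Fix $x\in X$ and write $K_s=K(x,4;\cdot,s)$ and $\nu_s=\nu_{x,4;s}$. To allow arbitrary collapsing, we normalize volume by
$$\mu_s=M\operatorname{vol}_s,\qquad M=\exp\int\log K_1\,d\nu_1 .$$
By (T3) there is $A_1=A_1(n)\ge1$ with
$$\nu_s\le A_1\mu_s\qquad(1\le s\le3). \tag{4.2}$$
By (T2) there is $r_0=r_0(n)$, and for each $s\in[2,3]$ a ball $B_s=B_{d_s}(z_s,r_0)$, such that
$$\nu_s(B_s)\ge1-\frac1{4A_1}\ge\frac34. \tag{4.3}$$
Put $B_s'=B_{d_s}(z_s,r_0+1)$.

**Lemma 4.1.**

(a) *There is $A_2=A_2(n)\ge1$ such that $\mu_s(B_s')\le A_2$ for all $s\in[2,3]$.*

(b) *For each $b>0$ there is $\eta=\eta(n,b)>0$ with the following property. If Borel sets $E_s\subset B'_s$ satisfy $\mu_s(E_s)\ge b$ for all $s\in[2,3]$, then $\nu_s(E_s)\ge\eta$ for some $s\in[2,3]$.*

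*Proof.* Let $\rho$ solve the heat equation with $\rho(\cdot,1)=K_1/(A_1M)$. Then $0<\rho\le1$ and $\int\rho(\cdot,1)\,d\mu_1\le1$. By (2.2) and Jensen's inequality,
$$\int\rho(\cdot,s)\,d\nu_s=\int\rho(\cdot,1)\,d\nu_1\ge 1/A_1.$$
By (4.3), $\rho(\cdot,s)\ge1/(2A_1)$ somewhere in $B_s$. Then (T1) gives $a_0=a_0(n)>0$ with
$$\rho(\cdot,s)\ge a_0\quad\text{on }B_s'\qquad(2\le s\le3). \tag{4.4}$$
Together with (4.1), this proves (a) with $A_2=e^{2n}/a_0$.

For (b), choose an integer $J>2e^{3n}/(a_0b)$. Put $s_0=1$ and $s_j=2+j/J$ for $1\le j\le J$. Suppose that $\nu_{s_j}(E_{s_j})<\eta$ for all $j\ge1$.

Let $h_j$ solve the heat equation starting at time $s_j$ from the indicator function of $E_{s_j}$. For $1\le i<j$ and $z\in B'_{s_j}$, (T1) and (4.3) give
$$\eta>h_i(x,4)=\int h_i(\cdot,s_j)\,d\nu_{s_j}\ge\tfrac34\,h_i(z,s_j)^2\,e^{-2J(r_0+1)^2}.$$
Choose $\eta=\eta(n,b)$ so small that this forces $h_i(z,s_j)\le a_0/(2J)$.

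Define $G_j=\rho-\sum_{1\le i\le j}h_i$ on $[s_j,4]$, and
$$I_j=e^{-ns_j}\int G_j(\cdot,s_j)_+\,d\mu_{s_j}.$$
At time $s_j$ we have $a_0/2\le G_{j-1}\le1$ on $E_{s_j}$, by (4.4). Hence $G_j=G_{j-1}-1\le0$ there, while $G_j=G_{j-1}$ elsewhere. Applying (4.1) to $G_{j-1}$, we get
$$I_j\le I_{j-1}-e^{-3n}a_0b/2 .$$
Since $I_0\le1$ and $I_J\ge0$, this contradicts the choice of $J$. ∎

## 5. From heat kernel measure to integrability

**Lemma 5.1.** *Let $s\in[2,3]$, and let $P\le0$ be an $\omega_s$-psh function with bounded Laplacian. Put $p(y)=\nu_{y,4;s}(\{P=0\})$. Then for every $a>0$,*
$$\int_{\{P\le-2a-1\}}e^{ap/2}\,\omega_4^n\ \le\ C_*:=e^{2n}\max_{2\le r\le4}[\omega_r]^n .$$

The constant $C_*$ is not dimensional, but it will not affect any exponent.

*Proof.* *Step 1: the solution operator.* Let $\Phi$ be smooth with $\omega_s+i\partial\bar\partial\Phi>0$. Solve
$$\partial_rw=\log\frac{(\omega_r+i\partial\bar\partial w)^n}{\omega_r^n},\qquad w(\cdot,s)=\Phi,$$
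and set $\mathcal S\Phi=w(\cdot,4)$. The forms $\omega'_r=\omega_r+i\partial\bar\partial w$ are a Kähler–Ricci flow in the classes $[\omega_r]$, so the solution exists on $[s,4]$.

We have $\mathcal S0=0$. The operator $\mathcal S$ preserves order and commutes with adding constants. It therefore extends, by uniform approximation, to continuous $\omega_s$-psh functions.

Jensen's inequality in time gives
$$\exp\Big(\frac{\mathcal S\Phi-\Phi}{4-s}\Big)\le\frac1{4-s}\int_s^4\frac{(\omega'_r)^n}{\omega_r^n}\,dr .$$
Since $\omega_4^n\le e^{2n}\omega_r^n$, it follows that
$$\int_X\exp\Big(\frac{\mathcal S\Phi-\Phi}{4-s}\Big)\,\omega_4^n\le C_*. \tag{5.1}$$
This remains true for continuous $\omega_s$-psh $\Phi$.

*Step 2: convexity.* We claim that $a\mapsto\mathcal S(\max(0,Q+a))$ is pointwise convex on $\mathbb R$ for every continuous $\omega_s$-psh $Q$. This is a case of [Be], and we include the proof.

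By uniform approximation, it suffices to treat $\Phi=G(Q+a)$, where $Q$ is smooth and strictly $\omega_s$-psh, and $G$ is smooth and convex with $0\le G'\le1$. The solution $w$ depends smoothly on $a$. Take all operators and norms with respect to $\omega'_r$. Differentiating the equation and using the Bochner formula, we get
$$(\partial_r-\Delta)\,\partial_aw=0,\qquad(\partial_r-\Delta)\,\partial_a^2w=-|\nabla\bar\nabla\partial_aw|^2,$$
$$(\partial_r-\Delta)|\nabla\partial_aw|^2=-|\nabla\bar\nabla\partial_aw|^2-|\nabla\nabla\partial_aw|^2 .$$
So $\partial_a^2w-|\nabla\partial_aw|^2$ is a supersolution of the heat equation. At time $s$ it equals $G''(1-G''|\nabla Q|^2)$. This is nonnegative, because the rank-one form $G''\,i\partial Q\wedge\bar\partial Q$ is at most $\omega'_s$. Hence $\partial_a^2w\ge0$, which proves the claim.

*Step 3: flattening $P$ near its contact set.* The function $-P$ is nonnegative with bounded Laplacian. The elliptic Harnack and gradient estimates give $|\nabla P|\le C(|P|/\ell+\ell)$ for all small $\ell>0$. Thus $|\nabla P|^2\le N|P|$ for some finite $N>0$, whose size is irrelevant.

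Since $\int_{-1}^0d\xi/|\xi|=\infty$, there is a smooth function $\kappa$ on $(-\infty,0]$, vanishing near $0$, such that
$$0\le\kappa'\le1,\qquad\kappa'=1\text{ on }(-\infty,-1],\qquad|\kappa''(\xi)|\le\frac1{N|\xi|}.$$
Then $i\partial\bar\partial\kappa(P)\ge-2\omega_s$. So $Q=\kappa(P)/2$ is continuous and $\omega_s$-psh. It satisfies $Q\le\min\{0,(P+1)/2\}$ and vanishes on a neighbourhood of $\{P=0\}$.

*Step 4: conclusion.* Choose a smooth function $0\le h\le1$ equal to $1$ on $\{P=0\}$ and supported in $\{Q=0\}$. Put $\Phi_a=\max(0,Q+a)$. Then $\Phi_0=0$, and $\Phi_b\ge bh$ for $b>0$. For small $b\in(0,a)$, convexity and monotonicity give
$$\mathcal S\Phi_a\ge\frac ab\,\mathcal S\Phi_b\ge\frac ab\,\mathcal S(bh).$$
The linearization of $\mathcal S$ at $0$ is the heat flow. Letting $b\to0$, we obtain
$$\mathcal S\Phi_a(y)\ge a\int h\,d\nu_{y,4;s}\ge a\,p(y).$$
On $\{P\le-2a-1\}$ we have $\Phi_a=0$. Since $4-s\le2$, the lemma follows from (5.1). ∎

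## 6. Proof of Theorem 1.4

**Proposition 6.1.** *Let the flow be defined on $[0,4]$. Let $\psi$ be $\omega_4$-psh with $\sup\psi<0$ and $\psi(x)\ge-1$. Then $c_y(\psi)\ge c_n\,e^{-d_4(x,y)^2/2}$ for all $y\in X$.*

*Proof.* Use the notation of §4 and fix the dimensional constants
$$b=\frac1{4A_0A_1},\qquad\delta=\frac b{A_2},\qquad\varepsilon=\frac\delta{40n},\qquad\eta=\eta(n,b).$$
Assume first that $\psi$ is smooth.

*Step 1: moving $\psi$ to earlier times.* For $s\in[2,4]$, define $s'\in[1,4]$ by $s=4\varepsilon+(1-\varepsilon)s'$. Put
$$u_s=\varepsilon\psi+\varepsilon\varphi_4+(1-\varepsilon)\varphi_{s'}-\varphi_s-5n\varepsilon .$$
Since $\ddot\varphi\le n$ on $[1,4]$,
$$\varepsilon\varphi_4+(1-\varepsilon)\varphi_{s'}-\varphi_s\le\tfrac n2\,\varepsilon(1-\varepsilon)(4-s')^2\le5n\varepsilon .$$
Hence $u_s\le\varepsilon\psi\le0$. The reference form in (2.1) is affine in time, so
$$\tilde\omega_s:=\omega_s+i\partial\bar\partial u_s=\varepsilon(\omega_4+i\partial\bar\partial\psi)+(1-\varepsilon)\omega_{s'}\ge(1-\varepsilon)\omega_{s'}>0 .$$
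It follows that
$$\partial_su_s=\log\frac{\omega_{s'}^n}{\omega_s^n}\le\log\frac{\tilde\omega_s^n}{\omega_s^n}-n\log(1-\varepsilon)\le\Delta u_s+2n\varepsilon .$$
Since $u_4(x)\ge-\varepsilon-5n\varepsilon$, formula (2.2) gives $\int(-u_s)\,d\nu_s\le10n\varepsilon=\delta/4$. Thus $\nu_s(\{u_s<-\delta\})\le1/4$. By (4.2) and (4.3),
$$\mu_s\big(B_s\cap\{u_s\ge-\delta\}\big)\ge\frac1{2A_1}\qquad(2\le s\le3). \tag{6.1}$$

*Step 2: the contact sets.* Let $P_s$ be the largest $\omega_s$-psh function below $\min(0,u_s/2+\delta)$, and put $E_s=B_s'\cap\{P_s=0\}$. Apply Lemma 3.1 to $u_s/2$ and multiply its conclusion by $M$. With (6.1) and Lemma 4.1(a), this gives
$$\mu_s(E_s)\ge\frac1{2A_0A_1}-\delta A_2=b\qquad(2\le s\le3).$$
By Lemma 4.1(b), $\nu_s(E_s)\ge\eta$ for some $s\in[2,3]$. For this $s$, (T1) gives
$$\nu_{y,4;s}(\{P_s=0\})\ge\eta^2e^{-d_4(x,y)^2/2}\qquad\text{for all }y .$$

*Step 3: integrability.* We have $P_s\le\varepsilon\psi/2+1$. Lemma 5.1 therefore shows that, for all $a,D>0$,
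$$\int_{B_{d_4}(x,D)\cap\{\psi<-4(a+1)/\varepsilon\}}\omega_4^n\ \le\ C_*\exp\Big(-\frac a2\,\eta^2e^{-D^2/2}\Big). \tag{6.2}$$

A general $\psi$ is a decreasing limit of smooth $\omega_4$-psh functions $\psi_j$ [BK]. These satisfy $\psi_j(x)\ge-1$, and $\sup\psi_j<0$ for large $j$. Their strict sublevel sets increase to those of $\psi$, so (6.2) holds for $\psi$.

Thus $e^{-c\psi}$ is integrable on $B_{d_4}(x,D)$ whenever $c<\frac18\varepsilon\eta^2e^{-D^2/2}$. Let $D$ decrease to $d_4(x,y)$. ∎

To prove (1.3), we may assume that $A=\sup\psi-\psi(x)$ is finite. Set
$$\hat\omega_s=\frac4\tau\,\omega_{t-\tau+\tau s/4}\quad(0\le s\le4),\qquad\hat\psi=\frac{\psi-\sup\psi}{2(\tau+A)}-\frac12 .$$
Then $\hat\psi$ is $\hat\omega_4$-psh, $\hat\psi\le-1/2$ and $\hat\psi(x)\ge-1$. Moreover $\hat d_4^{\,2}=4d_t^2/\tau$ and $c_y(\hat\psi)=2(\tau+A)\,c_y(\psi)$. Proposition 6.1 gives (1.3).

For (1.4), we may assume that $\operatorname{diam}(X,\omega_t)^2\le t$. Apply (1.3) with $\tau=\operatorname{diam}(X,\omega_t)^2$ and with $x$ a maximum point of $\psi$. ∎

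## 7. Proofs of Theorem 1.1 and Corollary 1.2

We use the following results.

* **Base-point-freeness** [HX, Theorem 1.4]. If $\beta$ is a Kähler class and $c_1(K_X)+\beta$ is nef, then this class is the pullback of a Kähler class under a holomorphic surjection $f:X\to Y$. Here $Y$ is a compact normal Kähler space and $f$ has connected fibres.
* **Cone theorem** (Hacon–Păun and Ou; see [HX, Theorem 1.3]). For $\beta$ Kähler, the dual of the nef cone is generated by its $(c_1(K_X)+\beta)$-nonnegative part and finitely many curves.
* **Mass concentration** ([De, §6]; see also [To, Theorem 1.3]). Let $\theta$ be a smooth closed semipositive $(1,1)$-form on a compact Kähler manifold of dimension $m$. Given finitely many distinct points $p_j$ and numbers $\lambda_j>0$ with $\sum(2\pi\lambda_j)^m<\int\theta^m$, there is a $\theta$-psh function with Lelong number at least $\lambda_j$ at each $p_j$.
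* **Boundedness of Fano degrees** [KMM]. A Fano manifold $F$ of dimension $k$ satisfies $c_1(F)^k\le C_k$.

### Proof of Theorem 1.1

Write $\alpha=[f^*\theta_Y]$, where $\theta_Y$ is a Kähler form on $Y$. On a general fibre $F$ we have $[\omega_0]|_F=2\pi Tc_1(F)$, so $F$ is a Fano manifold or a point. Integration along the fibres shows that $m=\dim Y\ge1$ and
$$0<V=c_1(F)^{n-m}\int_Y\theta_Y^m\le C_n\int_Y\theta_Y^m. \tag{7.1}$$
Let $X^\circ=f^{-1}(Y_{\rm reg})$.

**Claim.** *Let $y_1,\dots,y_k\in X^\circ$ have distinct images in $Y$, and let $\lambda_j>0$ satisfy $\sum(2\pi\lambda_j)^m<\int_Y\theta_Y^m$. Then there is an $f^*\theta_Y$-psh function $\phi$ on $X$ with $\operatorname{Lel}(\phi,y_j)\ge\lambda_j$ for all $j$.*

To see this, take a Kähler resolution of $Y$ that is an isomorphism over $Y_{\rm reg}$. Apply mass concentration to the pullback of $\theta_Y$, and pull the resulting function back to $X^\circ$. Lelong numbers do not decrease under holomorphic pullback. The function is bounded above, so it extends across the analytic set $X\setminus X^\circ$. This proves the claim.

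Now take a cover of $X$ by open $d_t$-balls $B_j$ of radii $r_j\le\sqrt t$. We may assume it is finite. Since $m\ge1$, we can choose points $y_j\in B_j\cap X^\circ$ with distinct images.

Any $\omega_t$-psh function $\psi$ attains its maximum at a point $x$ of some $B_j$. Then $d_t(x,y_j)<2r_j$, and (1.3) with $\tau=r_j^2$ gives
$$\operatorname{Lel}(\psi,y_j)\le A_3\,r_j^2\quad\text{for at least one }j, \tag{7.2}$$
where $A_3=A_3(n)$.

Put $\lambda_j=2A_3(T/t)\,r_j^2$, and suppose that $\sum(2\pi\lambda_j)^m<\int_Y\theta_Y^m$. With $\phi$ from the claim, the positive current
$$\frac tT\big(f^*\theta_Y+i\partial\bar\partial\phi\big)+\Big(1-\frac tT\Big)\omega_0$$
lies in $[\omega_t]$. Its potential has Lelong number at least $2A_3r_j^2$ at every $y_j$, contradicting (7.2). Therefore
$$\sum_jr_j^{2m}\ge\Big(\frac{t}{4\pi A_3T}\Big)^m\int_Y\theta_Y^m .$$
With (7.1), this proves (1.2).

If the diameter is at least $\sqrt t$, then (1.1) is immediate. Otherwise apply (1.2) to a single ball whose radius decreases to the diameter. ∎

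### Proof of Corollary 1.2

(a) By the rationality theorem [KM, Theorem 3.5], $T=p/q$ with positive integers $p,q$ and $q\le n+1$. Thus $T\ge1/(n+1)$, and $q\alpha/2\pi$ is an integral class. If $\alpha\neq0$, then $(q/2\pi)^mV$ is a positive integer, so $V^{1/m}\ge2\pi/(n+1)$. Apply (1.1).

(b) Write $\mathsf k=2\pi c_1(K_X)$, so that $[\omega_t]/t=\mathsf k+[\omega_0]/t$. The function $\lambda$ is homogeneous of degree one, and it does not decrease when a nef class is added. By (1.4) and the boundedness of $\mathcal K$, it suffices to prove
$$\lambda(\mathsf k+\beta)\ge c\,\|\mathsf k+\beta\|\quad\text{whenever }\beta\in\mathcal K\text{ and }\mathsf k+\beta\text{ is nef.}$$
Suppose this fails. Then there are $\beta_j\to\beta$ in $\mathcal K$ such that the classes $\xi_j=\mathsf k+\beta_j$ are nef and nonzero, and $\lambda(\xi_j)/\|\xi_j\|\to0$. The limit $\xi=\mathsf k+\beta$ is nef.

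If $\xi=0$, then $X$ is Fano. Its nef cone is generated by finitely many classes of nonzero effective divisors [KM, Chapter 3]. Hence $\lambda\ge c\|\cdot\|$ on the nef cone, a contradiction.

If $\xi\ne0$, then $\lambda(\xi)>0$, by base-point-freeness and the proof of the claim. Apply the cone theorem to $\mathsf k+\beta/2$, and write
$$2\xi_j-\xi=(\mathsf k+\beta/2)+(2\beta_j-3\beta/2).$$
For large $j$ the last summand is Kähler. So $2\xi_j-\xi$ is nonnegative on the $(\mathsf k+\beta/2)$-nonnegative part of the dual cone.

Let $\Gamma$ be one of the finitely many curves. If $\xi\cdot\Gamma=0$, then $(2\xi_j-\xi)\cdot\Gamma\ge0$ because $\xi_j$ is nef. If $\xi\cdot\Gamma>0$, the same holds for large $j$ by convergence. Thus $2\xi_j-\xi$ is nef for large $j$, and $\lambda(\xi_j)\ge\lambda(\xi)/2$. This is again a contradiction. ∎

## 8. Proof of Theorem 1.3

By [JS2, Theorem 1.2 and the discussion following it], $d_t(x,y)\to d_T(f(x),f(y))$ uniformly on $X\times X$.

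**Lower bound.** Take a finite cover of $(Y,d_T)$ by open balls of radii $r_j<\sqrt T$, and lift their centres to $X$. For $t$ close to $T$, the $d_t$-balls with these centres and radii cover $X$. Letting $t\to T$ in (1.2) gives $\sum r_j^{2m}\ge c_nV$. Hence $\mathcal H^{2m}(Y,d_T)\ge c_nV$.

**Upper bound.** Rescale so that $T=1$. From now on, constants may depend on $\omega_0$. We have $-C\le R\le C/(1-t)$ by [JS1, Theorem 1.1]. Perelman's noncollapsing theorem (see [ST]) then gives
$$\operatorname{vol}_s\big(B_{d_s}(x,r)\big)\ge c\,r^{2n}\qquad(r^2\le1-s). \tag{8.1}$$
We also use the following bounds, valid for $s<t<1$ [JS2, §2, Lemma 4.1 and its proof]:
$$K(x,t;y,s)\le\frac C{(t-s)^n},\quad K(y,t;y,s)\ge\frac c{(t-s)^n},\quad\int d_s(x,\cdot)^2d\nu_{x,t;s}\le C(t-s). \tag{8.2}$$

Let $t\in[1/2,1)$ and $0<\tau\le1/64$. We will show that
$$d_{t-\tau}(x,x')\le\sqrt\tau\quad\Longrightarrow\quad d_t(x,x')\le C\sqrt\tau. \tag{8.3}$$
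Let $\sigma_{x,\tau}$ be the restriction of $\operatorname{vol}_{t-\tau}$ to $B_{d_{t-\tau}}(x,\sqrt\tau)$, normalized to have mass one.

*Step 1: overlap of heat kernel measures.* If $d_{t-\tau}(x,x')\le\sqrt\tau$ and $2\tau\le t-s\le16\tau$, then
$$\sigma_{x',\tau}\le C\,\nu_{x,t;s}. \tag{8.4}$$
Indeed, by (8.2) there is a constant $\Lambda$ such that $B=B_{d_{t-\tau}}(x,\Lambda\sqrt\tau)$ has $\nu_{x,t;t-\tau}$-measure at least $1/2$.

Let $y\in B_{d_{t-\tau}}(x',\sqrt\tau)$. The function $K(\cdot,\cdot\,;y,s)$ is at most $C\tau^{-n}$ during $[t-3\tau/2,t-\tau]$, and at least $c\tau^{-n}$ at $(y,t-\tau)$. By (T1), it is at least $c\tau^{-n}$ on $B$ at time $t-\tau$. The semigroup property gives $K(x,t;y,s)\ge c\tau^{-n}$. Now (8.4) follows from (8.1) and $\operatorname{vol}_s\ge c\operatorname{vol}_{t-\tau}$.

*Step 2: an energy bound.* Put $v_s=\varphi_t-\varphi_s-(t-s)\dot\varphi_s$. By (2.1) and $R\geq -C$,
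$$v_t=0,\qquad v_s\le C(t-s)^2,\qquad(\partial_s-\Delta)v_s=n-\operatorname{tr}_{\omega_s}\omega_t.$$
Formula (2.2) therefore gives
$$\int_{t-4\tau}^t\!\int\operatorname{tr}_{\omega_s}\omega_t\;d\nu_{x,t;s}\,ds\le C\tau.$$
Choose $s\in[t-4\tau,t-2\tau]$ at which the inner integral is at most $C$.

*Step 3: chaining.* Let $h$ be $1$-Lipschitz for $d_t$. Then $|\nabla h|_s^2\le\operatorname{tr}_{\omega_s}\omega_t$ almost everywhere. The Hein–Naber Poincaré inequality [HN] gives
$$\operatorname{Var}_{\nu_{x,t;s}}(h)\le2(t-s)\int|\nabla h|_s^2\,d\nu_{x,t;s}\le C\tau.$$
By (8.4), each of $\sigma_{x,\tau}$, $\sigma_{x',\tau}$ and $\sigma_{x,\tau/4}$ is bounded by $C\nu_{x,t;s}$. So the means of $h$ for these three measures differ by at most $C\sqrt\tau$.

Apply this at the scales $4^{-k}\tau$ and sum over $k$. Since $\sigma_{x,4^{-k}\tau}\to\delta_x$, we get
$$\Big|h(x)-\int h\,d\sigma_{x,\tau}\Big|\le C\sqrt\tau.$$
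The same holds at $x'$. Thus $|h(x)-h(x')|\le C\sqrt\tau$, and taking $h=d_t(x,\cdot)$ proves (8.3).

*Step 4: counting.* Since $\alpha^{m+1}=0$, we have $\operatorname{vol}_s(X)\le C(1-s)^{n-m}$. Take $t\ge1-\tau$. By (8.1), a maximal $\sqrt\tau$-separated set in $(X,d_{t-\tau})$ has at most $C\tau^{-m}$ points. By (8.3), it is $C\sqrt\tau$-dense for $d_t$.

Taking $t$ close to $1$, we find that $(Y,d_T)$ is covered by $C\tau^{-m}$ balls of radius $C\sqrt\tau$. Hence $\mathcal H^{2m}(Y,d_T)<\infty$, and the upper Minkowski dimension is at most $2m$. Together with the lower bound, this proves the theorem. ∎
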